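# Luttinger Liquid Exponents of Non-Integrable Quantum Gases in 1D

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the ground state of a 1D Bose gas with a convex pair potential of power-law type, such as dipolar or van der Waals repulsion. At every density and coupling strength, we prove that the one-body density matrix decays as $|x|^{-1/(2K)+o(1)}$, uniformly in the size of the system. The parameter $K$ is given by the compressibility, as predicted by Haldane. The proof uses neither an exact solution nor a small parameter. For spinless fermions, we show that the momentum distribution has no jump at the Fermi momentum when $K\ne1$. For anyons, we determine the growth exponent of the central occupation number, with convergence in measure in the statistical parameter.

## 1 Introduction

Repelling bosons in one dimension are not expected to condense, even at zero temperature [PS]. Condensation should be replaced by a power law. If $e(\rho)$ is the ground state energy per unit length at density $\rho$ (with $\hbar=2m=1$), the harmonic fluid theory of Efetov–Larkin and Haldane [EL, H] predicts that the one-body density matrix behaves as
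$$\gamma(x)\sim |x|^{-1/(2K)},\qquad K=\pi\sqrt{2\rho/e''(\rho)}.\tag{1}$$
A critical exponent can thus be read off from the equation of state. See [C+] for the physics.

Solvable models support (1). For impenetrable point bosons, $K=1$, and the exponent $1/2$ follows from the asymptotics of Toeplitz determinants [Le, W]. For the Lieb–Liniger gas, the asymptotics has been derived from the Bethe ansatz, assuming the convergence of certain series [K].

Without solvability, rigorous results concern weak coupling. Renormalization group methods give anomalous exponents for weakly interacting fermions [BGPS, BFM], as first found in the Luttinger model [Lu, ML]. They do not cover the bosonic $\gamma$, which is non-local in the fermions. At strong coupling, the recent Gaussian free field limit of [DKLM] concerns the six-vertex model, which is again integrable.

For a wide class of repulsive potentials with scattering length $a$, Agerskov, Reuvers and Solovej [ARS] proved that
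$$e(\rho)=\tfrac{\pi^2}{3}\rho^3\bigl(1+2\rho a+o(\rho)\bigr)\qquad(\rho\to0).\tag{2}$$
They asked whether the growth $N^{1/2-\rho a+\dots}$ of the zero-momentum occupation, predicted for the Lieb–Liniger gas in [CMT], also holds for other potentials. They asked the same for anyons. By (2), this is the dilute case of (1). We prove (1) itself, at all densities, for a class of potentials for which no exact solution is known.

### 1.1 Main theorem

Fix $\rho>0$. On a circle of length $L=N/\rho$, consider
$$H_N=-\sum_{i=1}^N\partial_{x_i}^2+\frac12\sum_{i,j=1}^N\ {\sum_{m\in\mathbb Z}}'\,v(|x_i-x_j+mL|),\tag{3}$$
where the prime omits the terms with $i=j$, $m=0$. Let $E(N,L)$ be the bosonic ground state energy and $\Psi_B\ge0$ the normalized ground state. Put
$$\gamma_N(x)=N\int\Psi_B(0,x_2,\dots,x_N)\Psi_B(x,x_2,\dots,x_N)\,dx_2\cdots dx_N .$$
The largest eigenvalue of this kernel is the zero-momentum occupation $\lambda_0=\int_0^L\gamma_N$.

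**Assumptions on the potential.** The function $v$ is smooth on $(0,\infty)$ and tends to zero at infinity. For some $s>2$ and $p>4$, and all $j\ge1$,
$$v''>0,\qquad |v^{(j+2)}(r)|\le C_jr^{-j}v''(r),\qquad \liminf_{r\to0}r^sv(r)>0,\qquad \limsup_{r\to\infty}r^pv''(r)<\infty.\tag{4}$$
Examples are $gr^{-s}$ with any $g>0$ and $s>2$, and finite sums of these. The second condition implies that, for some $q\ge p$,
$$C^{-1}\min(r^q,r^{-q})\le v''(r)\le C(r^{-p}+r^{-q}).$$

**Theorem 1 (bosons).** *Assume (4). The limit $e(\rho)=\lim E(N,L)/L$ is a $C^2$ function with $e''>0$. Fix $\rho>0$ and define $K$ by (1). For every $\epsilon>0$ there is $x_0$ such that, for all $N$ and all $x_0\le x\le L/2$,*
$$x^{-\frac1{2K}-\epsilon}\le\gamma_N(x)\le x^{-\frac1{2K}+\epsilon}.\tag{5}$$
*In particular, $\lambda_0=N^{\max(1-\frac1{2K},\,0)+o(1)}$.*

The upper bound follows from Proposition 5 in Section 2, and the lower bound from Proposition 11 in Section 3.

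**Remark 1.** Since $x_0$ does not depend on $N$, (5) holds in every thermodynamic limit. To our knowledge, this is the first proof of the exponent (1) for a continuum gas without an exact solution.

**Remark 2.** The class (4) excludes non-convex potentials, compactly supported potentials, hard cores and delta functions. For these, we do not answer the question of [ARS].

### 1.2 Proof strategy

The potential is not integrable at the origin, so particles cannot pass each other. Put $\xi=1/\rho$ and label the particles in order. The configuration space becomes
$$\Omega=\{z\in\mathbb R^{\mathbb Z}:\ z_i<z_{i+1},\ z_{i+N}=z_i+L\},$$
with coordinates $z_0,\dots,z_{N-1}$. The potential energy is the convex function $V(z)=\sum_{ij}v(z_j-z_i)$, where $\sum_{ij}$ runs over $0\le i<N$ and $j>i$.

Let $\Psi$ be the ground state on $\Omega$, extended by zero. Integrals $dz$ are taken modulo translations, and we normalize $\Psi$ so that $\nu=\Psi^2dz$ is a probability measure. Moving particle $0$ past $n$ others to the position $y$ gives
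$$\mathsf T(z,y)=(z_1,\dots,z_n,y,z_{n+1},\dots,z_{N-1}).$$
For $0<x<L$, we then have
$$\gamma_N(x)=\rho\sum_{n=0}^{N-1}G_n(x),\qquad G_n(x)=\int\Psi(z)\,\Psi(\mathsf T(z,z_0+x))\,dz=G_{N-1-n}(L-x).\tag{6}$$

The map $\mathsf T$ has two effects. It displaces $n$ coordinates by about $\xi$, and it shifts the pattern of gaps by one label. Suppose $\nu$ were the ground state measure of a harmonic chain, with covariance $\omega^{-1}$, where $\omega=c\sqrt{-\Delta}$ on $\mathbb Z_N$. The displacement alone would then produce the overlap
$$\exp\Bigl(-\frac{\xi^2}8\langle 1_{[1,n]},\omega1_{[1,n]}\rangle\Bigr)\asymp n^{-\eta},\qquad \eta=\frac{c\,\xi^2}{4\pi}.\tag{7}$$
If $c^2=2\rho^3e''(\rho)$, then $\eta=1/(2K)$.

We first justify the harmonic approximation for slowly varying displacements. In imaginary time the gas is an elastic medium with random spring constants, which we homogenize. This step adapts ideas from gradient interface models [BL, NS, FS, AW] to the ground state diffusion. It gives the upper bound.

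For the lower bound, we must show that the shift of labels costs only $n^{o(1)}$, although it changes $n$ gaps by order one. We run two copies of the diffusion, with the noise shifted by one label in the second copy. Away from the two ends of the block, the copies nearly agree after relabeling. Exchanging them gradually has a small cost, which an IMS-type identity controls.

### 1.3 Spinless fermions and anyons

As in [ARS], the anyonic ground state with parameter $\kappa\in[0,\pi]$ is $\exp\bigl(-\frac{i\kappa}2\sum_{i<j}\operatorname{sgn}(x_i-x_j)\bigr)\Psi_B$. The eigenfunctions of its one-body density matrix are plane waves, and the eigenvalues are
$$\lambda(\kappa,k)=\rho\sum_{n=0}^{N-1}e^{-i\kappa n}\int_0^Le^{ikx}G_n(x)\,dx,\qquad kL\in\kappa(N-1)+2\pi\mathbb Z.\tag{8}$$
For $N$ odd, $\lambda(\pi,k)$ is the momentum distribution of the periodic Fermi gas. Without interaction, it jumps from $1$ to $0$ at $k_F=\pi\rho$.

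**Theorem 2 (spinless fermions).** *Assume (4) and $K\ne1$. Let $0<\alpha<\min\bigl(1,\frac12(K+K^{-1})-1\bigr)$. There are a neighbourhood of $k_F$ and a constant $C$ such that, for all odd $N$ and all $k,k'\in\frac{2\pi}L\mathbb Z$ in this neighbourhood,*
$$|\lambda(\pi,k)-\lambda(\pi,k')|\le C|k-k'|^\alpha .$$

The number $\frac12(K+K^{-1})-1$ is the anomalous exponent of the Luttinger model.

For anyons, let $\lambda_0(\kappa)=\lambda(\kappa,\kappa(N-1)/L)$ be the occupation of the mode that continues the bosonic zero mode.

**Theorem 3 (anyons).** *Assume (4), and put $\mu(\kappa)=1-\frac1{2K}-\frac K2\bigl(\frac\kappa\pi\bigr)^2$. Then $\lambda_0(\kappa)\le N^{\max(\mu(\kappa),0)+o(1)}$, uniformly in $\kappa\in[0,\pi]$. Moreover, $\log\lambda_0(\kappa)/\log N\to\mu(\kappa)$ in $L^1([0,\kappa_1])$ whenever $\mu(\kappa_1)>0$.*

For $K=1$ this agrees with the formula for impenetrable anyons in [SC]. Both theorems are proved in Section 4, using complex translations in the spirit of McBryan and Spencer [MS].

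### 1.4 Power laws and the dilute limit

For $v=gr^{-s}$, we have $K<1$ at every density and coupling, so Theorem 2 always applies. To see this, note that by scaling the energy per particle is $\xi^{-2}\phi(y)$, where $y^{s+1}=g\xi^{2-s}$. The function $y^{s+1}r^{-s}$ is jointly convex, so $\phi$ is convex (Appendix A). It is also unbounded, nondecreasing, concave in $y^{s+1}$ and at least $\pi^2/3$. Hence $\phi>\pi^2/3$, and $\phi(y(\xi))$ is convex and decreasing in $\xi$. Therefore
$$\rho^3e''(\rho)=\partial_\xi^2(\xi^{-2}\phi)\ge6\xi^{-4}\phi>2\pi^2\rho^4 .$$

In the dilute limit, we recover the exponent proposed in [ARS] after averaging over a narrow window of densities.

**Corollary 4.** *Assume (4) and $\int_1^\infty v(r)r^{6+\epsilon}dr<\infty$ for some $\epsilon>0$. There is $h=h(\rho)\to0$ such that the exponent $\eta=1/(2K)$ satisfies, as $\rho\to0$,*
$$\int_{-1}^1\eta\bigl(\rho(1+th)\bigr)^2(1+th)(1-|t|)\,dt=\bigl(\tfrac12+\rho a\bigr)^2+o(\rho).\tag{9}$$

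Indeed, the left side is the second difference of $e$ with step $\rho h$, divided by $8\pi^2\rho^3h^2$. Insert (2) and let $h$ tend to zero slowly enough.

### 1.5 Open problems

1. **Non-convex potentials.** Theorem 1 should hold at low density for every nonzero repulsive potential of short range. Convexity is essential to our proof.
2. **Amplitudes.** We do not prove that $x^{1/(2K)}\gamma(x)$ converges, or that the exponent in Theorem 2 is optimal.
3. **Pointwise statements.** The limit in Theorem 3 should hold for each $\kappa$, and (9) should hold without averaging.

## 2 Upper bound in Theorem 1

**Proposition 5 (Upper bound in Theorem 1).** *The function $e$ is $C^2$, with $e''>0$. Let $c^2=2\rho^3e''(\rho)$ and $\eta=c\xi^2/4\pi$. For $\epsilon,M>0$ there is $C$ such that, for $0\le n\le N/2$, $|s|\le M$ and all $x$,*
$$e^{s(x-n\xi)}G_n(x)\le C(1+n)^{-\eta+s^2/(\pi c)+\epsilon}.\tag{10}$$

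Taking $s$ small, of either sign, and summing in (6) gives the upper bound in (5).

Constants $C$ never depend on $N$ or $n$, and are locally uniform in $\rho$. We write $\|\cdot\|_m$ for the $L^m$ norm and $|\cdot|$ for the Euclidean norm.

### 2.1 The ground state diffusion

Put $b=2\nabla\log\Psi$, $A=-\nabla b$ and $\mathcal L=\Delta+b\cdot\nabla$. The ground state is log-concave, so $A\ge0$. Differentiating the Schrödinger equation gives
$$\mathcal Lb=2\nabla V,\qquad A^2-\mathcal LA=2\nabla^2V.\tag{11}$$
Let $X(t)$, $t\in\mathbb R$, be the stationary solution, modulo translations, of
$$dX=b(X)\,dt+\sqrt2\,dB .$$
Let $\mathcal F_t$ be generated by the increments of $B$ before time $t$. Appendix A shows that $X$ stays in $\Omega$ and that its gaps are adapted to $\mathcal F_t$. It also shows that, for fixed $N$, the derivatives of $\log\Psi$ have all moments. This justifies taking expectations in Itô's formula.

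For a sequence $w$, put $\nabla_{ij}w=w_j-w_i$. Define
$$u_i=X_i-\xi i,\qquad r_{ij}=\nabla_{ij}X,\qquad a_{ij}=2v''(r_{ij}),\qquad \mathcal Q(w)=|\dot w|^2+\sum_{ij}a_{ij}(\nabla_{ij}w)^2 .$$
A single index on $\nabla$, $r$ or $a$ refers to the pair $(i,i+1)$.

A random variable is *local* if it is bounded, has bounded Malliavin derivative, and depends only on the increments of finitely many $B_i$ on an interval $[-t_0,0]$. Local variables are dense in $L^m(\mathcal F_0)$. The translate of a random variable $\psi$ by $i$ labels and time $t$ is written $\psi_i(t)$.

**Lemma 6 (a priori bounds).** *For every $m<\infty$ the following hold.*

(a) *We have $\|\sup_{[0,1]}r_i^{\pm1}\|_m\le C$, $\ \|\sup_{[0,t]}|X_i-X_i(0)|\|_m\le C\sqrt t$ and $\mathbb E\,e^{r_i^{3/2}/C}\le C$. Also $\|a_{ij}\|_m\le C(j-i)^{-p}$ and $\|a_{ij}^{-1}\|_m\le C(j-i)^q$.*

(b) *If $f$ is a real unit Fourier mode with wave number $k$, $0<|k|\le\pi$, then $\mathbb E(f\cdot u)^2\le C/|k|$ and $\mathbb E(f\cdot u(t)-f\cdot u(0))^2\le2|t|$. For $|t|\le10N$,*
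$$\|u_i(t)-u_j(0)\|_m^2\le C\log(2+|i-j|+|t|).$$

(c) *Let $\Phi$ be a $C^1$ function of the gaps at time $0$ and of finitely many local variables. With $D_i$ the Malliavin derivative in $B_i$ at fixed gaps,*
$$\|\Phi-\mathbb E\Phi\|_m^2\le C\sum_i\bigl(\|\partial_{r_i}\Phi\|_{2m}^2+\|D_i\Phi\|_{2m}^2\bigr).$$

The proof is in Appendix A.

Let $w$ be adapted and absolutely continuous. If $w$ and $\dot w$ have all moments, Itô's formula for $\langle w,Aw\rangle$ and (11) give
$$\mathbb E\int_{t_0}^{t_1}|\dot w+Aw|^2=\mathbb E\int_{t_0}^{t_1}\mathcal Q(w)+\bigl[\mathbb E\langle w,Aw\rangle\bigr]_{t_0}^{t_1}.\tag{12}$$
Put $Y=X+w$ and $\theta=\dot w+b(X)-b(Y)$, so that $Y$ has the additional drift $\theta$. As long as $Y$ stays in $\Omega$,
$$d\log\frac{\Psi(Y)}{\Psi(X)}=\tfrac12\dot w\cdot dX+\bigl(\tfrac14|\dot w|^2+V(Y)-V(X)\bigr)dt-\tfrac1{\sqrt2}\theta\cdot dB-\tfrac14|\theta|^2dt .\tag{13}$$

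A *control* is a bounded adapted $\theta$ with compact support in time. It defines a process $Y$ that equals $X$ before the control starts. Since $A\ge0$, we have $|Y-X|\le\int|\theta|$.

For an infinitesimal control, the response solves $\dot w+Aw=\theta$. Write $\partial_\theta\Phi$ for the corresponding derivative of $\Phi$. Martingale representation, Girsanov's theorem and (12) give
$$\operatorname{Var}\Phi=2\sup_\theta\frac{(\mathbb E\,\partial_\theta\Phi)^2}{\mathbb E\int|\theta|^2},\qquad \mathbb E\int\mathcal Q(w)\le\mathbb E\int|\theta|^2 .\tag{14}$$

For finite controls we use the Boué–Dupuis formula [BD]. For a bounded function $\Phi$ of the gaps at one time, it states that
$$\log\mathbb E\,e^{\Phi(X)}=\sup_\theta\bigl(\mathbb E\,\Phi(Y)-\mathcal H\bigr),\qquad \mathcal H=\tfrac14\mathbb E\int|\theta|^2 .\tag{15}$$
(Apply it conditionally on $\mathcal F_{-t}$ and let $t\to\infty$.) Take expectations in (13) and integrate $b\cdot\dot w$ by parts using (11). The boundary term is nonnegative because $\log\Psi$ is concave. With $w=Y-X$, this gives
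$$\mathcal H\ge\mathbb E\int\Bigl(\tfrac14|\dot w|^2+\sum_{ij}D_{ij}(\nabla_{ij}w)\Bigr),\qquad D_{ij}(h)=v(r_{ij}+h)-v(r_{ij})-v'(r_{ij})h\ge0 .\tag{16}$$

### 2.2 The effective stiffness

Let $X,X'$ be two stationary solutions in a common filtration, possibly on different rings. Let $\tilde a_{ij}$ be the average of $2v''$ between $r_{ij}$ and $r'_{ij}$. It satisfies the same moment bounds as $a_{ij}$.

Let $\phi$ be a compactly supported Lipschitz function on $\mathbb Z\times\mathbb R$, and suppose the two noises agree on its support. Put $g=X-X'-g^0$, where the random number $g^0$ is known before the support of $\phi$ begins. On that support, (11) shows that $\dot g_i$ has drift $\sum_j\tilde a_{ij}(g_i-g_j)$. Testing with $\phi^2g$ gives the Caccioppoli identity
$$\mathbb E\int\Bigl(|\partial_t(\phi g)|^2+\sum_{i<j}\tilde a_{ij}\bigl(\nabla_{ij}(\phi g)\bigr)^2\Bigr)=\mathbb E\int\Bigl(|\dot\phi g|^2+\sum_{i<j}\tilde a_{ij}g_ig_j(\nabla_{ij}\phi)^2\Bigr).\tag{17}$$

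We now realize all rings on one probability space, using the noises $B_i$ with $-N/2<i\le N/2$.

**Lemma 7.** *As $N\to\infty$ and $L/N\to\xi$, each $r_i(0)^{\pm1}$ converges in every $L^m$. The limits of the gaps are the translates of one $\mathcal F_0$-measurable variable.*

*Proof.* Take rings $(N,\xi)$ and $(N',\xi')$ with $N,N'>10R$. Drive them by noises that agree for $|i|\le2R$ and are otherwise independent. Apply (17) with a cutoff on scale $R$ and $g^0=X_0(-2R)-X_0'(-2R)$. By Lemma 6, the right side is at most $C(\log R+|\xi-\xi'|^2R^2)$. By Cauchy–Schwarz, there are $|i|,|t|\le R$ with
$$\mathbb E|r_i(t)-r_i'(t)|\le\delta:=C\bigl(R^{-1}\sqrt{\log R}+|\xi-\xi'|\bigr).$$
Translate $(i,t)$ to the origin. The two gaps are conditionally independent given the shared noise. They are therefore within $2\delta$ in $L^1$ of the same function of that noise. This gives the Cauchy property on the common space. Approximation by functions of finitely many noises gives translation covariance, and Lemma 6(a) gives convergence in $L^m$. ∎

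We define two kinds of trial fields for the limiting coefficients. Below, $\psi$ is local and $h\in C_c^\infty(0,\infty)$.

A *corrector* $\chi$ is a finite sum of variables $\int h(t)\psi(-t)\,dt$. Its energy is
$$\mathbb E\Bigl[\dot\chi^2+\sum_{m\ge1}a_{0m}(m+\chi_m-\chi_0)^2\Bigr].$$
Let $c^2$ be the infimum of these energies. By Cauchy–Schwarz, $c^2\ge1/\mathbb E\,a_0^{-1}>0$.

Next, let $\varphi$ be a finite sum of variables $\int h(t)\,\mathbb E[\psi(t)|\mathcal F_0]\,dt$. The process $\varphi(t)$ has a drift $\varphi^\circ(t)$, obtained by replacing $h$ by $-h'$. A *flow* consists of such a $\varphi$ and finitely many local variables $\tau_{0m}$, whose translates $\tau_{ij}$ satisfy
$$\sum_{i\le0<j}\tau_{ij}=1+\varphi^\circ .$$
With $\varpi=\varphi_{-1}-\varphi_0$, its energy is $\mathbb E[\varpi^2+\sum_m\tau_{0m}^2/a_{0m}]$.

**Lemma 8.** *The infimum $\lambda$ of the energies of flows is at most $c^{-2}$.*

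*Proof.* Flows form an affine space. Let $(\varpi,\tau)$ be the element of least energy in its closure, and put $F^0=\varpi$ and $F^m=\tau_{0m}/a_{0m}$. For every flow $(\varpi',\tau')$,
$$\mathbb E\Bigl[F^0\varpi'+\sum_mF^m\tau'_{0m}\Bigr]=\lambda=\mathbb E\Bigl[(F^0)^2+\sum_ma_{0m}(F^m)^2\Bigr].$$
The constant flow gives $\mathbb EF^1=\lambda$. Varying $\tau'_{0m}$ gives $F^m=\sum_{i=0}^{m-1}F^1_i$. Varying $h$ and $\psi$ gives $\partial_tF^1_i=\nabla_iF^0$. Hence there is a field $Z$ with adapted increments such that
$$\dot Z_i=F^0_i-\mathbb EF^0,\qquad \nabla_iZ=F^1_i-\lambda .$$
By the mean ergodic theorem, $\mathbb E|Z_i(t)-Z_0(0)|=o(|i|+|t|)$.

Let $\phi^R$ be a probability density on $\{|j|\le R,\ -R\le t\le0\}$ with gradient $O(R^{-3})$. Let $[\,\cdot\,]$ denote truncation to $[-\delta R,\delta R]$, and put
$$\chi^R=\sum_j\int\phi^R_j(t)\,[Z_0(0)-Z_j(t)]\,dt .$$
This variable is bounded and $\mathcal F_0$-measurable, and
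$$\dot\chi^R=\beta_0(F^0-\mathbb EF^0)+O(\delta),\qquad \chi^R_m-\chi^R_0=\beta_m(F^m-\lambda m)+O(\delta m).$$
Here $\beta_m\in[0,1]$, and $\beta_m\to1$ in probability as $R\to\infty$. By dominated convergence, the energy of $\chi^R/\lambda$ is at most $1/\lambda+o(1)$ as $R\to\infty$ and then $\delta\to0$.

To turn $\chi^R$ into a corrector, mollify it in time, and then replace $\chi^R$ under the integral by a local variable close to it in $L^4$. This changes the energy arbitrarily little. Thus $c^2\le1/\lambda$. ∎

**Lemma 9.** *The limit $e$ exists and is $C^2$, and $c^2=2\rho^3e''(\rho)$.*

*Proof.* The function $e_N(\xi)=E(N,N\xi)/N$ is convex. Its derivative is $P_N(\xi)=N^{-1}\mathbb E\sum_{ij}(j-i)v'(r_{ij})$. To see this, add $\delta$ to all gaps of the ground state, after cutting it off at gaps of size $|\delta|^{1/2}$. This gives $e_N(\xi+\delta)\le e_N(\xi)+\delta P_N(\xi)+o(\delta)$ for both signs of $\delta$.

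Drive the rings $(N,\xi')$ and $(N,\xi'')$ by the same noise, and put $g=(X''-X')/(\xi''-\xi')$. After a translation, $g_i-i$ is periodic, bounded, adapted and stationary. As for (17), every such field $\zeta$ with $\dot\zeta\in L^2$ satisfies
$$\mathbb E\Bigl[\dot g\cdot\dot\zeta+\sum_{ij}\tilde a_{ij}\nabla_{ij}g\,\nabla_{ij}\zeta\Bigr]=0 .$$
So $g$ minimizes the energy with coefficients $\tilde a$ among the fields $i+\zeta_i$. The minimum per particle is
$$\tilde c^{\,2}=\frac1N\mathbb E\sum_{ij}\tilde a_{ij}(j-i)\nabla_{ij}g=2\,\frac{P_N(\xi'')-P_N(\xi')}{\xi''-\xi'} .$$
Every corrector gives an upper bound on $\tilde c^{\,2}$. Every flow satisfies $\mathbb E[\varpi\cdot\dot g+\sum_{ij}\tau_{ij}\nabla_{ij}g]=N$, and so gives a lower bound by Cauchy–Schwarz. By Lemmas 7 and 8, $\tilde c^{\,2}\to c^2$ as $N\to\infty$ and $\xi',\xi''\to\xi$.

Hence $P=\lim P_N$ is $C^1$, with $2P'=c^2$. Since $e_N(\xi)\to0$ as $\xi\to\infty$, uniformly in $N$, the functions $e_N$ converge as well. Their limit is $\xi e(1/\xi)$, whose second derivative is $\rho^3e''(\rho)$. ∎

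By Lemma 7, a fixed nearly optimal corrector or flow has nearly the same energy on all large rings.

### 2.3 Exponential moments

Let $\omega=c\sqrt{-\Delta}$ on $\mathbb Z_N$. For $\sum_if_i=0$, write $\|f\|_-^2=\langle f,\omega^{-1}f\rangle$.

**Lemma 10.** *For $\epsilon,M>0$ there is $C$ such that, if $\sum_if_i=0$ and $|f|\le M$,*
$$\mathbb E(f\cdot u)^2\le(1+\epsilon)\|f\|_-^2+C,\qquad \log\mathbb E\,e^{f\cdot u}\le\tfrac12(1+\epsilon)\|f\|_-^2+C .$$

*Proof.* We may assume that $N$ is large. Put $U=(2\omega)^{-1}e^{-\omega|t|}f$ and $\bar\tau_i=c^2\nabla_iU$. Since $-\ddot U+\omega^2U=f\delta(t)$,
$$\int\bigl(\dot U\cdot\dot w+\bar\tau\cdot\nabla w\bigr)=f\cdot w(0),\qquad \int\bigl(|\dot U|^2+c^{-2}|\bar\tau|^2\bigr)=\tfrac12\|f\|_-^2 .$$
Take a flow with energy at most $(1+\epsilon)c^{-2}$. Define
$$\Pi_i=\dot U_i+\bar\tau_{i-1}\varphi_{i-1}-\bar\tau_i\varphi_i,\qquad J_{ij}=\bar\tau_i\tau_{ij}\quad(j-i\ge2).$$
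Define $J_{l,l+1}$ by requiring $\sum_{i\le l<j}J_{ij}=\bar\tau_l(1+\varphi_l^\circ)+\dot{\bar\tau}_l\varphi_l$. Integration by parts shows that the processes $w$ in (14) and (16) satisfy
$$\mathbb E\,f\cdot w(0)=\mathbb E\int\Bigl(\Pi\cdot\dot w+\sum_{ij}J_{ij}\nabla_{ij}w\Bigr).\tag{18}$$
Up to terms bounded by nearby values of $|\nabla\bar\tau|+|\dot{\bar\tau}|$, we have $\Pi_i=\dot U_i+\bar\tau_i\varpi_i$ and $J_{ij}=\bar\tau_i\tau_{ij}$. These error terms have squared $L^2$ norm at most $C|f|^2$. Since $\mathbb E\varpi=0$,
$$\mathbb E\int\Bigl(|\Pi|^2+\sum_{ij}J_{ij}^2/a_{ij}\Bigr)\le\tfrac12(1+2\epsilon)\|f\|_-^2+C .\tag{19}$$
The variance bound follows from (14), (18) and Cauchy–Schwarz.

For the exponential moment, use (15). By (4), $D_{ij}(h)\ge\frac14(1-\epsilon)a_{ij}h^2$ when $|h|/r_{ij}$ is small. By convexity there is therefore $\epsilon'>0$ such that
$$Jh\le(1-\epsilon)D_{ij}(h)+(1-\epsilon)^{-2}J^2/a_{ij}\qquad\text{for all }h>-r_{ij},\text{ if }|J|\le\epsilon'a_{ij}r_{ij}.$$

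It remains to treat the event $|J_{ij}|>\epsilon'a_{ij}r_{ij}$. Only pairs of bounded length occur. We have $|J_{ij}|\le\tau_i^*$, where $\tau^*_i$ is a constant times the maximum of $|\bar\tau|+|\dot{\bar\tau}|$ near $i$. By Lemma 6(a), the event has probability at most $C(\tau_i^*)^{15}$. Applying (15) to truncations of $r_l^{3/2}/C$ gives $\|\nabla_{ij}w\|_{3/2}\le C(1+\mathcal H)^{2/3}$. By Hölder's inequality, these events contribute at most
$$C(1+\mathcal H)^{2/3}\int\sum_i(\tau_i^*)^6$$
to (18). The integral is bounded, because $|\tau^*(t)|\le C|f|$ and $\max_i\tau^*_i(t)\le C|f|(1+|t|)^{-1/2}$.

Together with (16) and (19), this gives
$$\mathbb E\,f\cdot w(0)-\mathcal H\le\frac{1+2\epsilon}{2(1-\epsilon)^2}\|f\|_-^2+C(1+\mathcal H)^{2/3}-\epsilon\mathcal H .$$
The sum of the last two terms is bounded above. ∎

### 2.4 Proof of Proposition 5

For $n=0$, use $G_0(x)\le\nu(r_0>x)^{1/2}$ and Lemma 6(a). Let $1\le n\le N/2$ and $N\ge4$. A Fourier sum gives
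$$\langle1_{[1,n]},\omega1_{[1,n]}\rangle=\frac{2c}\pi\log n+O(1).$$
Let $f^0$ be $-\frac\xi2\omega1_{[1,n]}$, with its entry at site $0$ moved to site $N-1$. With $z'=\mathsf T(z,y)$, define
$$F(z)=f^0\cdot z+s(z_1+z_n-2z_0),\qquad F'(z')=-f^0\cdot z+s(2y-z_1-z_n).$$
The second expression is a function of $z'$ because $f^0_0=0$. We have $F+F'=2s(y-z_0)$. At fixed $x=y-z_0$, the map $z\mapsto z'$ preserves Lebesgue measure. Hence
$$e^{sx}G_n(x)\le(\mathbb E\,e^{F})^{1/2}(\mathbb E\,e^{F'})^{1/2}.$$
The means satisfy
$$\mathbb EF+\mathbb EF'=\xi\sum_{i=1}^nf_i^0+2s(n+1)\xi=-4\eta\log n+2sn\xi+O(1).$$
The coefficient vectors of $F$ and $F'$ are $\pm f^0+s(\delta_n-\delta_0)$, up to discrete gradients of vectors of bounded Euclidean norm. Such gradients have bounded $\|\cdot\|_-$ norm. Moreover, $|f^0|\le C$ and
$$\|f^0\|_-^2=(2\eta+o(1))\log n,\qquad \|\delta_n-\delta_0\|_-^2=\tfrac{2}{\pi c}\log n+O(1).$$
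Lemma 10 and the parallelogram law give (10). ∎

## 3 Lower bound in Theorem 1

**Proposition 11 (Lower bound in Theorem 1).** *For every $\epsilon>0$ there is $n_0$ such that $G_n(x)\ge n^{-\eta-\epsilon}$ whenever $n_0\le n\le N/2$ and $|x-n\xi|\le\xi$.*

With (6), this completes the proof of Theorem 1. Section 3.1 treats smooth displacements, and Sections 3.2 and 3.3 treat the shift of labels. Throughout, $\varrho=\varrho(i,t)$ is the distance from $(i,t)$ to the nearer of the points $(0,0)$ and $(n,0)$ on the cylinder.

### 3.1 Smooth displacements of the ground state

For adapted $w$ on $[0,t_1]$, define the action
$$S_X(w)=\int_0^{t_1}\Bigl[\tfrac12\dot w\cdot dX+\bigl(\tfrac14|\dot w|^2+V(X+w)-V(X)\bigr)dt\Bigr]+\log\frac{\Psi(X(t_1))}{\Psi(X(t_1)+w(t_1))}.\tag{20}$$
Set $S_X(w)=\infty$ if $X+w$ leaves $\Omega$. The exponential of the last two terms in (13) is a nonnegative local martingale, so
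$$\mathbb E\bigl[e^{-S_X(w)}\bigm|\mathcal F_0\bigr]\le\frac{\Psi(X(0)+w(0))}{\Psi(X(0))}.\tag{21}$$

**Lemma 12.** *Let $X^1,\dots,X^l$, with $l\le3$, be stationary solutions in a common filtration. If $\sum_jS_{X^j}(w^j)\le M$ with probability at least $1-\epsilon$, then with probability at least $1-2\epsilon$,*
$$\prod_j\frac{\Psi(X^j(0)+w^j(0))}{\Psi(X^j(0))}\ge\tfrac18e^{-M}.$$

*Proof.* By (21) and Hölder's inequality, the product is at least $\mathbb E[e^{-\sum_jS_{X^j}(w^j)/l}|\mathcal F_0]^l$. With probability at least $1-2\epsilon$, the event $\sum_j S_{X^j}(w^j)\le M$ has conditional probability at least $1/2$. ∎

Take a nearly optimal corrector $\chi$. Let $\iota(t)$ be a smooth cutoff that vanishes until $\chi(t)$ depends only on the noise after time $0$, and equals $1$ one unit of time later. For deterministic $U$ on $\mathbb Z_N\times[0,\infty)$, put
$$w_i=U_i+\iota\,\chi_i\nabla_iU .\tag{22}$$
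Then $w(0)=U(0)$, and
$$\mathbb E\int\mathcal Q(w)\le(1+\epsilon)\int\bigl(|\dot U|^2+c^2|\nabla U|^2\bigr)+C\int\bigl(|\nabla\dot U|^2+|\nabla^2U|^2\bigr)+C\sup_t|\nabla U|^2 .\tag{23}$$
Indeed, where $\iota=1$, we have $\dot w_i=\dot U_i+\dot\chi_i\nabla_iU$ and $\nabla_{ij}w=(j-i+\chi_j-\chi_i)\nabla_iU$, up to second derivatives of $U$. Also $\mathbb E\dot\chi=0$. We use these expansions for $j-i\le m_0$. Longer pairs contribute at most $Cm_0^{3-p}\int|\nabla U|^2$. The last term in (23) accounts for the initial times.

A *profile with core $R$* is a smooth function $U$ on the half-cylinder $t\ge0$ which vanishes for $\varrho\ge Cn$ and satisfies
$$|\partial^\alpha U|\le C_\alpha(R+\varrho)^{-|\alpha|}\qquad(|\alpha|\ge1).\tag{24}$$
Its energy is $I(U)=\frac14\iint\bigl((\partial_tU)^2+c^2(\partial_xU)^2\bigr)\le C\log n$.

**Lemma 13.** *Fix $\delta,\epsilon\in(0,1)$ and $M,m\ge1$. Let $U$ be a profile with core $R=n^\delta$. Put $h=U(0)$ and $\bar I=I(U)+\epsilon\log n$. For large $n$, there is a function $\tilde\Psi(z,\zeta)$, holomorphic for $|\zeta|\le M$, with the following properties.*

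(a) *For real $s$, $\ \|\tilde\Psi(\cdot,s)-\Psi(\cdot+sh)\|_{L^2(dz)}\le n^{-m}$.*

(b) *For real $s,s'$, $\ |\tilde\Psi(z,s+is')|\le2e^{s'^2\bar I}\,\Psi(z+sh)$.*

*Moreover, with $C_0$ depending only on $c$ and the constants in the definition of a profile:*

(c) *Outside a set of $\nu$-measure $n^{-\epsilon^2}$, $\ \Psi(z+h)\ge e^{-I(U)}n^{-C_0\epsilon}\Psi(z)$.*

*Proof.* Take $w$ from (22), with $t_1$ beyond its support. Then $\dot w_l^2+(\nabla_lw)^2\le\lambda_l$, where $\lambda=C(R+\varrho)^{-2}1_{\{\varrho\le Cn\}}$.

Apply Lemma 6(c) to $\mathcal Q(w)$ at a fixed time. Its derivatives are bounded in norm by the convolution of $\lambda$ with a summable kernel. Hence
$$\Bigl\|\int\mathcal Q(w)-\mathbb E\int\mathcal Q(w)\Bigr\|_{m'}\le C\int|\lambda(t)|\,dt\le CR^{-1/2}\qquad\text{for every }m' .$$
Let $\mathcal G$ be the event that $\frac14\int\mathcal Q(w)\le\bar I$ and that all gaps on the support of $\lambda$ exceed $R^{-1/2}$. By (23) and Lemma 6(a), $\mathbb P(\mathcal G^c)$ is smaller than any power of $n$.

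On $\mathcal G$, we have $|\nabla_{ij}w|\le CR^{-1/2}r_{ij}$. By (4), a Taylor polynomial $\mathcal P$ of $s\mapsto S_X(sw)$, of high enough fixed degree, is accurate to $n^{-2m}$ for $|s|\le2M$. For bounded complex $\zeta$,
$$\mathcal P(\zeta)=\mathcal P'(0)\zeta+\tfrac14\zeta^2\int\mathcal Q(w)+o(1).$$
Define
$$\tilde\Psi(z,\zeta)=\Psi(z)\,\mathbb E_z\bigl[e^{-\mathcal P(\zeta)};\mathcal G\bigr],$$
where $\mathbb E_z$ is conditional on $X(0)=z$. Property (b) follows from (21).

On $\mathcal G$, we also have $\epsilon S_X(w)+S_X(-\epsilon w)\le\epsilon(1+\epsilon)\bar I+o(1)$. Hölder's inequality and (21) give
$$\Psi(z+h)^{\epsilon}\,\Psi(z-\epsilon h)\ge\bigl(\tfrac12\mathbb P_z(\mathcal G)\,e^{-\epsilon\bar I}\,\Psi(z)\bigr)^{1+\epsilon}.$$
Outside a set of measure $2n^{-2\epsilon^2}$, we have $\mathbb P_z(\mathcal G)\ge\frac12$ and $\Psi(z-\epsilon h)\le n^{\epsilon^2}\Psi(z)$. This proves (c).

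For (a), we show that (21) is nearly an equality. The noise can be recovered from the path, so $w$ is an adapted functional of the path. Extend it to all paths $W$, by setting the local variables in the definition of $\chi$ to zero once $W$ has left $\Omega$. Then $\dot w$ is still bounded.

By Girsanov's theorem on Wiener space and the Feynman–Kac formula, there is a probability measure $\tilde{\mathbb P}$ under which $W+sw$ is the stationary diffusion. On paths $W$ that stay in $\Omega$,
$$d\tilde{\mathbb P}=\frac{\Psi(z+sh)}{\Psi(z)}\,e^{-S_W(sw)}\,d\mathbb P,\qquad z=W(0).$$
The deficit $\Delta(z)=\Psi(z+sh)-\Psi(z)\mathbb E_z[e^{-S_X(sw)};\mathcal G]$ lies in $[0,\Psi(z+sh)]$. Therefore
$$\int\Delta^2\,dz\le\int\Psi(z+sh)\Delta(z)\,dz=\tilde{\mathbb P}(W\notin\mathcal G).$$

Let $\mathcal G'$ be the event that $W+sw$ has gaps above $R^{-1/2}$ on the support of $\lambda$, and that its coefficients satisfy $\int\sum_{ij}a_{ij}(j-i)\sum_{i\le l<j}\lambda_l\le C\log n$. As before, $\tilde{\mathbb P}(\mathcal G'^c)$ is smaller than any power of $n$. On $\mathcal G'$, the paths $W$ and $W+4sw$ stay in $\Omega$, and $|S_W(4sw)-4S_W(sw)|\le C\log n$.

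By (21), $\mathbb E\,e^{-S_X(4sw)}\le1$. Hölder's inequality with exponents $2,4,4$ now gives $\tilde{\mathbb P}(\mathcal G'\setminus\mathcal G)\le n^C\,\mathbb P(\mathcal G^c)^{1/4}$. This proves (a). ∎

We need two particular profiles. Let $(\mathsf r,\alpha)$ be polar coordinates for $(x,ct)$ around the origin.

- The profile $U^R$ vanishes for $\mathsf r\le R$ and equals $\xi(1-\alpha/\pi)$ for $2R\le\mathsf r\le n/4$. Around $(n,0)$ it is the mirror image of this. We extend it, independently of $R$, so that $U^R(0)$ equals $\xi$ on $[2R,n-2R]$ and vanishes outside $[R,n-R]$.
- The profile $\hat U^R$ equals $-\log(n/R)$ for $\mathsf r\le R$ and $-\log(n/\mathsf r)$ for $2R\le\mathsf r\le n/4$. Around $(n,0)$ it has the opposite sign. It vanishes outside the two half-discs $\mathsf r\le n/2$.

Direct integration gives
$$I(U^R)=2\eta\log(n/R)+O(1),\qquad I(\hat U^R)=\tfrac{\pi c}2\log(n/R)+O(1).\tag{25}$$

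For a vector $h$ that is constant near $0$ and near $n$, put $h^\sharp_i=h_{i-1}$ for $1\le i\le n$, and $h^\sharp_i=h_i$ otherwise. Then
$$\mathsf T(z+h^\sharp,\,y+h_n)=\mathsf T(z,y)+h .\tag{26}$$
If $h=U(0)$ for a combination $U$ of the two profiles, then $h^\sharp=U^\sharp(0)$ for the profile
$$U^\sharp(x,t)=U(x,t)+\xi^{-1}U^{R/4}(x,t)\bigl(U(x-1,t)-U(x,t)\bigr).$$
Its energy is $I(U)+O(1)$.

### 3.2 Two copies with shifted noise

We first show that the long waves of $u$ are nearly linear functions of the noise. Let $\Gamma$ be the stationary solution, modulo translations, of $d\Gamma=-\omega\Gamma\,dt+\sqrt2\,dB$.

**Lemma 14.** *If $f$ is a real unit Fourier mode with wave number $k\neq0$, then $\mathbb E(f\cdot(u-\Gamma))^2=o(1/|k|)$ as $k\to0$, uniformly in $N$.*

*Proof.* Write $\omega f=\omega_kf$. Apply (12) and (23) with $U=e^{-\omega_kt}f$. This gives
$$\mathbb E(f\cdot b)^2=\mathbb E\langle f,Af\rangle\le(1+o(1))\,\omega_k .$$
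Lemma 10 gives $\mathbb E(f\cdot u)^2\le(1+o(1))/\omega_k$. Integration by parts gives $\mathbb E(f\cdot b)(f\cdot u)=-1$. Hence $F=f\cdot b+\omega_kf\cdot u$ satisfies $\mathbb EF^2=o(\omega_k)$. Finally, $f\cdot(u-\Gamma)(0)=\int_0^\infty e^{-\omega_kt}F(-t)\,dt$. ∎

Let $\sigma(i)=i+1$ for $0\le i<n$, let $\sigma(n)=0$, and let $\sigma$ fix the other labels. Define a second noise by $dB_i'=dB_{\sigma(i)}$ for $|t|\le n$, and $dB'=dB$ otherwise. Let $X'$ be the corresponding solution, with $X'=X$ for $t\le-n$. Put $\mathcal R=[0,n]\times[-n,n]$ and
$$d_i(t)=\begin{cases}u_{i+1}(t)-u_i'(t)&\text{if }0\le i<n\text{ and }|t|\le n,\\ u_i(t)-u_i'(t)&\text{otherwise.}\end{cases}$$
Away from $\partial\mathcal R$, the noises cancel in $d$. By an *average* of $d$ we mean its mean, at a fixed time, over an interval of labels containing neither $0$ nor $n$.

**Lemma 15.** *Let $\bar d_1,\bar d_2$ be averages over intervals of length at least $\ell$, contained in a space-time region of diameter $r\ge\ell$. Then $\|\bar d_1-\bar d_2\|_4^2\le o(1)\,r/\ell$ as $\ell\to\infty$, uniformly in all other parameters.*

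*Proof.* Let $\mathcal A(u)=f^1\cdot u(t_1)-f^2\cdot u(t_2)$ be the corresponding difference of averages. By Lemma 6(b), shifting an interval by one label has a negligible effect. So it suffices to estimate $\mathcal A(u)-\mathcal A(u')$.

The Fourier modes of $u-\Gamma$ are uncorrelated, and its zero mode is constant. By Lemmas 6(b) and 14,
$$\mathbb E\,\mathcal A(u-\Gamma)^2\le\frac CN\sum_{k\ne0}\min\Bigl(r,\frac{\epsilon(k)}{|k|}\Bigr)\min\bigl(1,(\ell k)^{-2}\bigr)=o(1)\,\frac r\ell ,$$
where $\epsilon(k)$ is bounded and tends to zero with $k$. The same holds for $u'-\Gamma'$.

Next, $\mathcal A(\Gamma)=\sqrt2\int h\cdot dB$, where $h(t)=e^{-\omega(t_1-t)}f^11_{t<t_1}-e^{-\omega(t_2-t)}f^21_{t<t_2}$. Therefore
$$\mathbb E\,\mathcal A(\Gamma-\Gamma')^2\le2\int\bigl(|\nabla h|^2+(h_0-h_n)^2\bigr)\le C/\ell .$$
Here we used that $|f^j|^2\le1/\ell$, and that $e^{-\omega t}f^j$ has oscillation at most $C\min(1/\ell,1/t)$.

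This proves the claim in $L^2$. The same Fourier sum and log-concavity give $\|\mathcal A(u)\|_8^2\le Cr/\ell$, and likewise for $u'$. Interpolation gives the claim in $L^4$. ∎

We now pass from averages to individual particles. Let $\check r_l$ be half the smallest gap of $X$ or $X'$ with index within distance $1$ of $l$. Put
$$\hat a_{ij}=C(j-i)^{-p-1}\sum_{i\le l<j}(1+\check r_l^{-q}).$$
By Jensen's inequality, $2v''(r)\le\hat a_{ij}$ and $|v'(r)|\le(j-i)\hat a_{ij}$ whenever $r\ge\sum_{i\le l<j}\check r_l$. For a field $g$, define
$$\mathcal D_l(g)=g_l^2+\sum_{i\le l<j}(j-i)\hat a_{ij}(g_i^2+g_j^2).$$
Since $(\nabla_{ij}\phi)^2\le(j-i)\sum_{i\le l<j}(\nabla_l\phi)^2$, every function $\phi$ satisfies
$$|\dot\phi g|^2+\sum_{i<j}\hat a_{ij}|g_ig_j|(\nabla_{ij}\phi)^2\le\sum_l\bigl(\dot\phi_l^2+(\nabla_l\phi)^2\bigr)\mathcal D_l(g).\tag{27}$$

**Lemma 16.** *Let $\Box$ be a square of side $r\le n/10$ such that its concentric triple $3\Box$ does not meet $\partial\mathcal R$. Let $\bar d$ be an average over at least $r/C$ labels, all within distance $Cr$ of $\Box$. Then, uniformly as $r\to\infty$,*
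$$r^{-2}\,\mathbb E\int\sum_{l:(l,t)\in\Box}\mathcal D_l(d-\bar d)\,dt\to0 .$$

*Proof.* By Lemma 15, we may assume that $\bar d$ is an average on the lower side of $2\Box$. By Lemma 6(b), pairs longer than $r^{1/4}$ contribute $o(1)$ to $\mathbb E\mathcal D_l$. We may therefore extend the formula that defines $d$ on $3\Box$ to all labels. Then (17) applies to $g=d-\bar d$ on $2\Box$.

For $1\le s\le2$, let $\mathcal K(s)$ be the quantity in the lemma, with $s\Box$ in place of $\Box$. Lemma 6 gives $\mathcal K(2)\le C\log r$.

Let $\mathcal I$ be an interval of length $\ell\ge\sqrt r$. By Lemma 6(c), at any fixed time,
$$\sum_{l\in3\mathcal I}\bigl(\check r_l^{-q}+\tilde a_l^{-1}\bigr)\le C\ell,$$
except with probability smaller than any power of $r$. The exceptional event is negligible by Hölder's inequality. Outside it, the remaining part of $\sum_{l\in\mathcal I}\mathcal D_l(g)$ is at most
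$$C\ell\max_{3\mathcal I}g^2\le C\ell\,\bar g_{\mathcal I}^{\,2}+C\ell^2\sum_{l\in3\mathcal I}\tilde a_l(\nabla_lg)^2,$$
where $\bar g_{\mathcal I}$ is the mean of $g$ over $\mathcal I$.

We estimate the first term by Lemma 15, and the second by (17) and (27). For $s'-s\ge C\ell/r$, this gives
$$\mathcal K(s)\le o(1)\,\frac r\ell+\frac{C\ell^2}{r^2(s'-s)^2}\,\mathcal K(s').$$
Take $s_j=2-1/j$, and let $\ell$ be a small constant times $r/j^2$. Then $\mathcal K(s_j)\le o(1)j^2+\frac12\mathcal K(s_{j+1})$ for $j\le\log r$. Iterating gives $\mathcal K(1)=o(1)$. ∎

### 3.3 The cost of shifting the labels

**Lemma 17.** *Let $z$ have law $\nu$, and let $y$ be uniform in the middle third of $(z_n,z_{n+1})$. Given $\delta>0$, let $R_0$ be large, and then let $n$ be large. With probability at least $0.9$,*
$$\Psi\bigl(\mathsf T(z,y)-U^{R_0}(0)\bigr)\ge n^{-\delta}\Psi(z).$$

*Proof.* We take $z=X(0)$ and work on the time interval $[0,3n]$. Auxiliary independent variables are included in $\mathcal F_0$. Let $\epsilon$ be small in terms of $\delta$, and $R_0$ large in terms of $\epsilon$. Each of the few exceptional events below will have probability less than $10^{-3}$.

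*Step 1: the slowly varying part of $d$.* For $*\in\{0,n\}$ and $R_0\le2^j\le n/10$, let $m_{*,j}$ be the average of $d(0)$ over $*+[1,2^j]$. For the next value of $j$, put $m_{*,j}=0$. This is an average of $d$ at time $-2n$.

Let $\mathsf u$ be uniform in $[0,1)$, and round these numbers to $\hat m_{*,j}=\epsilon\lfloor m_{*,j}/\epsilon+\mathsf u\rfloor$. Put
$$\Lambda=\sum_{*,j}(\hat m_{*,j}-\hat m_{*,j+1})\,\phi_{*,j},$$
where $\phi_{*,j}$ is a smooth cutoff equal to $1$ within distance $2^j$ of $(*,0)$, and to $0$ beyond distance $2^{j+1}$. By Lemma 15,
$$\mathbb E|\hat m_{*,j}-\hat m_{*,j+1}|=\mathbb E|m_{*,j}-m_{*,j+1}|\to0\qquad(j\to\infty).$$
The coefficients of $\Lambda/\epsilon$ thus form an integer vector of length $O(\log n)$, with expected $\ell^1$ norm $o(\log n)$. With probability $1-o(1)$, $\Lambda$ therefore belongs to a deterministic set of $n^{o(1)}$ functions.

Put $g=d-\Lambda$. By Lemma 6, $\|g_i(t)\|_m^2\le C\log(R_0+\varrho)$.

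*Step 2: the exchange.* Choose $\vartheta$ with values in $[0,\pi/2]$ and gradient at most $C/\varrho$, such that:

- $\vartheta=0$ where $\varrho\le R_0$ or $\operatorname{dist}(\cdot,\partial\mathcal R)\le\varrho/C$;
- $\vartheta=\pi/2$ on $\{t=0,\ \varrho\ge2R_0\}$ and where $\operatorname{dist}(\cdot,\mathcal R)\ge n$.

Put $w=g\sin^2\vartheta$. Define $\tilde w$ by $\tilde w_{\sigma(i)}=w_i$ for $t\le n$, and $\tilde w=w$ for $t\ge n$. Both are adapted and absolutely continuous. Consider
$$Y=X'+\Lambda+w,\qquad \tilde Y=X-\tilde w .$$

By Lemma 6 and a union bound, we may assume that all gaps exceed $(R_0+\varrho)^{-1/4}$, and that $|g|+\varrho|\nabla\Lambda|\le(R_0+\varrho)^{1/4}$ everywhere. Each gap of $Y$, $\tilde Y$ and $X'\pm\Lambda$ is a convex combination of corresponding gaps of $X$ and $X'$, up to an error $C(R_0+\varrho)^{-3/4}$. So the gap with index $l$ is at least $\check r_l$.

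*Step 3: its cost.* We estimate
$$\Sigma=S_{X'}(\Lambda+w)+S_X(-\tilde w)-S_{X'}(\Lambda).$$
At time $3n$, we have $Y=X$ and $\tilde Y=X'$, so the terminal terms in (20) cancel. The stochastic integrals cancel as well. The remaining kinetic term at each site is
$$-\tfrac12\,\partial_t(g\sin^2\vartheta)\,\partial_t(g\cos^2\vartheta)\le\tfrac12\dot\vartheta^2g^2 .$$

Consider a pair $ij$ that does not meet $\partial\mathcal R$. Put $r=\nabla_{ij}(X'+\Lambda)$, $\alpha=\nabla_{ij}(g\sin^2\vartheta)$ and $\alpha'=\nabla_{ij}(g\cos^2\vartheta)$. The corresponding distance in $X$ is $r+\alpha+\alpha'$. The pair therefore contributes
$$v(r+\alpha)+v(r+\alpha')-v(r)-v(r+\alpha+\alpha')=-\alpha\alpha'\int_0^1\!\!\int_0^1v''(r+s\alpha+s'\alpha')\,ds\,ds' .$$
This is at most $\hat a_{ij}|g_ig_j|(\nabla_{ij}\vartheta)^2$, because of the identity
$$\alpha\alpha'=\bigl(\nabla_{ij}(g\sin\vartheta\cos\vartheta)\bigr)^2-g_ig_j\sin^2(\nabla_{ij}\vartheta).$$

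Cover the support of the gradient of $\vartheta$ by squares as in Lemma 16, with boundedly many on each dyadic scale. Near each square, $\Lambda$ is within $C\epsilon$ in $L^4$ of a nearby average of $d$. By (27) and Lemma 16, the upper bounds found so far have total expectation at most $C\epsilon^2\log n$.

A pair that meets $\partial\mathcal R$ contributes only if one of its endpoints is displaced. Its length is then at least $\varrho/C$, with $\varrho$ evaluated at that endpoint. By the bound on $v'$, the expected total contribution of these pairs is at most
$$C\int\sum_i(R_0+\varrho)^{2-p}\log(R_0+\varrho)\,dt\le C,$$
since $p>4$.

Finally, $S_{X'}(\Lambda)+S_{X'}(-\Lambda)\le\int\bigl(|\dot\Lambda|^2+\sum_{ij}\hat a_{ij}(\nabla_{ij}\Lambda)^2\bigr)$, and the right side has expectation at most $C\epsilon^2\log n$. By Markov's inequality, we may assume that
$$S_{X'}(\Lambda+w)+S_X(-\tilde w)+S_{X'}(-\Lambda)\le\tfrac\delta4\log n .\tag{28}$$

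*Step 4: the two ends.* Let $y'$ be uniform in the middle third of $(X'_{-1}(0),X'_0(0))$. Let $z''$ be obtained from $X'(0)$ by removing particle $n$ and inserting a new particle $0$ at $y'$. Define
$$Y^*=\mathsf T(z,y)-U^{R_0}(0),\qquad \tilde Y^*=z''+\bigl(U^{R_0}(0)+\Lambda(0)\bigr)^\sharp .$$
Both lie in $\Omega$. They agree with $Y(0)$ and $\tilde Y(0)$, except at $O(R_0)$ sites near $0$ and $n$. At those sites the differences are tight, uniformly in $n$ and $N$, and the gaps are bounded below in terms of $R_0$.

Add $(1-t/t_0)_+(Y^*-Y(0))$ to $Y$, and do the same for $\tilde Y$. By Lemma 6(a), for small enough $t_0=t_0(R_0)$, these gaps stay bounded below on $[0,t_0]$, outside an exceptional event. The change of the action involves only the increments of these $O(R_0)$ particles and the forces acting on them. It is therefore tight. So (28) still holds, with $\delta/3$ in place of $\delta/4$.

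*Step 5: conclusion.* Lemma 12 gives, with probability at least $0.95$,
$$\frac{\Psi(Y^*)}{\Psi(X(0))}\cdot\frac{\Psi(\tilde Y^*)}{\Psi(X'(0))}\cdot\frac{\Psi(X'(0)-\Lambda(0))}{\Psi(X'(0))}\ge n^{-\delta/2}.$$
We may assume that the gaps of $X'(0)$ next to $0$ and $n$ lie in $[1/C,C]$. Suppose first that $\Lambda$ is replaced by a fixed function. A change of variables then shows that the last two factors have bounded second moments on this event. By Step 1 and a union bound, both are at most $n^{o(1)}$ with probability $1-o(1)$. ∎

### 3.4 Proof of Proposition 11

Fix a small $\delta>0$, put $R=n^\delta$, and take $(z,y)$ and $R_0$ as in Lemma 17. Define
$$\tilde z=\mathsf T(z,y)-U^{R_0}(0),\qquad \hat z=z-U'(0),\qquad U'=(U^{R_0}-U^R)^\sharp .$$
The function $U'$ is supported in $\varrho\le CR$ and has gradient at most $C/(R_0+\varrho)$. If all gaps exceed $(R_0+\varrho)^{-1/4}$, then
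$$S_X(U')+S_X(-U')\le\int\mathcal Q(U').$$
The right side has expectation at most $C\delta\log n$. Also $\Psi(z+U'(0))\le100\,\Psi(z)$ with probability at least $0.99$. By Lemmas 12 and 17 and the a priori bounds, there is an event of probability at least $2/3$ on which

- $\Psi(\hat z)\ge n^{-C_1\delta}\Psi(z)$ and $\Psi(\tilde z)\ge n^{-C_1\delta}\Psi(z)$;
- the gaps next to $0$ and $n$ lie in $[1/C,C]$;
- $|y-z_0-n\xi|\le C\sqrt{\log n}$.

Here $C_1$ does not depend on $\delta$. On this event, the laws of $\hat z$ and $\tilde z$ are bounded by $Cn^{2C_1\delta}\nu$. If we apply Lemma 13(c) with $\epsilon^2=3C_1\delta$, its exceptional sets are therefore hit with probability $o(1)$.

For $s=\pm\delta$, put
$$z^*=\hat z+\bigl(-\tfrac12U^R(0)+s\hat U^R(0)\bigr)^\sharp,\qquad y^*=y+s\log(n/R).$$
By (26), $\mathsf T(z^*,y^*)=\tilde z+\frac12U^R(0)+s\hat U^R(0)$. By (25), each of the two profiles has energy at most $(\eta/2+C\delta)\log n$. Hence, with probability at least $1/2$,
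$$\Psi(z^*)\,\Psi(\mathsf T(z^*,y^*))\ge n^{-\eta-C\sqrt\delta}\,\Psi(z)^2 .$$
The map $(z,y)\mapsto(z^*,y^*)$ is a translation, and it adds $2s\log(n/R)$ to $y-z_0$. Integrating, we find that $G_n$ has mass at least $n^{-\eta-C\sqrt\delta}$ in each of the two intervals $n\xi\pm[\delta\log n,\,3\delta\log n]$.

By Prékopa's theorem, $G_n$ is log-concave. So $G_n(x)\ge n^{-\eta-C\sqrt\delta}/\log n$ for every $x$ between these intervals. Since $\delta$ is arbitrary, the proposition follows. ∎

## 4 Fermions, anyons and the proofs of Theorems 2 and 3

Put $\hat G_n(k)=\int e^{ik(x-n\xi)}G_n(x)\,dx$.

**Proposition 18.** *For $\epsilon>0$, $0\le n\le N/2$ and $k$ in a bounded subset of $\mathbb C$,*
$$|\hat G_n(k)|\le C(1+n)^{-\eta-\operatorname{Re}(k^2)/(\pi c)+\epsilon}.$$

*Proof.* For bounded $n$, use (10). Otherwise put $R=n^\delta$, $h=\hat U^R(0)$ and $\ell=2\log(n/R)$. By (26), for every real $s$,
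$$\hat G_n(k)=\iint\Psi(z+sh^\sharp)\,\Psi(\mathsf T(z,y)+sh)\,e^{ik(y-z_0-n\xi+s\ell)}\,dz\,dy .$$
Replace the two factors $\Psi$ by the functions $\tilde\Psi$ of Lemma 13 for $(\hat U^R)^\sharp$ and $\hat U^R$. Replace $s$ by $\zeta$, and call the result $\Phi(\zeta)$. By Lemma 13(b) and (10), $\Phi$ is holomorphic on $|\zeta|\le M$ and bounded there by $n^C$, with $C$ independent of $m$.

For real $s$, we have $|\Phi(s)-\hat G_n(k)|\le n^{C-m/2}$. Indeed, the error $\Delta$ in either factor is at most three times that factor, and $\|\Delta\|_2\le n^{-m}$. Integrating out the position of the additional particle produces one gap $r$, and $\int\Delta^2r\le Cn^{-m}$ by Cauchy–Schwarz. The other factor, multiplied by the exponential, has $L^2$ norm at most $n^C$ by Lemma 10.

The two-constants theorem [R], applied to a half-disc, gives
$$|\Phi(is')-\hat G_n(k)|\le n^{C-m/C}\qquad(|s'|\le M/2).$$
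This is negligible for large $m$. By Lemma 13(b) and (25),
$$|\Phi(is')|\le Cn^{2M^2\epsilon}\exp\bigl((\pi cs'^2-2s'\operatorname{Re}k)\log(n/R)\bigr)\,\hat G_n(i\operatorname{Im}k).$$
Choose $s'=\operatorname{Re}k/(\pi c)$, and bound the last factor by (10). Since $\delta$ and $\epsilon$ are arbitrary, the claim follows. ∎

For $k=\kappa\rho$, we have $k^2/(\pi c)=\frac K2(\kappa/\pi)^2$.

**Proof of Theorem 2.** By the symmetry in (6),
$$\lambda(\pi,k)=2\rho\operatorname{Re}\sum_{n=0}^{(N-1)/2}(-1)^ne^{ikn\xi}\hat G_n(k),$$
where the last term has weight $\frac12$. By Proposition 18, $|\hat G_n(k)|\le C(1+n)^{-1-\alpha}$ in a complex neighbourhood of $k_F$. By Cauchy's estimate, the derivative of the $n$th term is at most $C(1+n)^{-\alpha}$ for real $k$ near $k_F$. Splitting the sum at $n=|k-k'|^{-1}$ proves the theorem. ∎

**Proof of Theorem 3.** The expression
$$\lambda_0(\kappa)=\rho\sum_{n=0}^{N-1}\int e^{i\kappa((N-1)x/L-n)}G_n(x)\,dx$$
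is an entire function of $\kappa$. The symmetry in (6) maps the terms with $n>N/2$ to terms with $n\le N/2$ and parameter $-\kappa$. Proposition 18 therefore gives
$$|\lambda_0(\kappa)|\le N^{\max(\operatorname{Re}\mu(\kappa),\,0)+o(1)},$$
locally uniformly in $\mathbb C$. This proves the upper bound.

Choose $\kappa_2>\kappa_1$ with $\mu(\kappa_2)>0$. Then $\operatorname{Re}\mu>0$ on the disc $|\kappa|\le\kappa_2$. For suitable $\epsilon_N\to0$, the function
$$\phi_N=\operatorname{Re}\mu+\epsilon_N-\frac{\log|\lambda_0|}{\log N}$$
is nonnegative and superharmonic on this disc. By Theorem 1, $\phi_N(0)\to0$.

The Poisson–Jensen formula writes $\phi_N$ as a positive superposition of Poisson kernels and Green functions. Each of these has an integral over $[0,\kappa_1]$ that is at most a constant times its value at $0$. Hence $\int_0^{\kappa_1}\phi_N\le C\phi_N(0)\to0$. ∎

## Appendix A: Some facts about the ground state

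We prove the facts used in Section 2.1, including Lemma 6.

**1. Convexity.** By the Trotter formula and Prékopa's theorem [BL], the kernel of $e^{-tH_N}$ on $\Omega$ is log-concave, jointly in its two arguments and in $L$. Hence $\Psi$ and the finite-dimensional distributions of $X$ are log-concave, and $E(N,L)$ is convex in $L$. The energy is likewise convex in any parameter in which $V$ is jointly convex.

By Borell's lemma [B], all $L^m$ norms of an affine function of a log-concave vector are comparable. Since $\mathbb E\,r_i=\xi$, we get $\|r_i\|_m\le C$.

**2. Small gaps.** Confining the particles to disjoint intervals shows that $E(N,L/2)\le CN$. By convexity, $E(N,L)-E(N,L+1)\le C$.

Let $F(r_0)$ be bounded and Lipschitz. Adding $1$ to the gap $r_0$ turns $F\Psi$ into a trial state on the ring of length $L+1$. The kinetic energy is unchanged, and $V$ decreases by at least $v(r_0)-v(1)$. Thus
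$$\mathbb E\bigl[F^2(v(r_0)-C)\bigr]\le2\,\mathbb E\,F'^2 .$$
Take $F=\max(r_0,\delta)^{-m}$ and let $\delta\to0$. Since $r^2v(r)\to\infty$ at the origin, we get $\|r_0^{-1}\|_{2m}\le C$. Jensen's inequality gives $\|r_{ij}^{\pm1}\|_m\le C(j-i)^{\pm1}$, and hence the bounds on $a_{ij}^{\pm1}$.

For fixed $N$, the Harnack and Schauder estimates bound each derivative of $\log\Psi$ by a negative power of $\min_ir_i$. So these derivatives have all moments.

**3. The process.** The diffusion is the ground state transform of $e^{-tH_N}$. It is conservative and reversible, so it never leaves $\Omega$. The forward–backward martingale decomposition [LZ] gives
$$\Bigl\|\sup_{[0,t]}|F(X)-F(X(0))|\Bigr\|_m\le C\sqrt t\,\|\nabla F\|_m\qquad(m\ge2).$$
Taking $F=z_i$ and $F=r_i^{-1}$ gives the bounds on suprema in Lemma 6(a).

The matrix $A$ is positive definite on vectors orthogonal to the constants. Indeed, at a zero of $\langle g,Ag\rangle$ we would have $Ag=0$ and $\mathcal L\langle g,Ag\rangle\ge0$, contradicting (11).

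Take two copies of $X$ that are conditionally independent given $B$. Their distance modulo translations is stationary, and it is strictly decreasing unless it vanishes. So the copies coincide, and the gaps are functions of $B$. The gaps and noise before time $t$ are jointly independent of the later noise. Hence the gaps are adapted. This justifies (12)–(16).

**4. Concentration.** For every $w$,
$$(\nabla_iw(0))^2\le C\Bigl(1+\int_{-1}^0a_i^{-1}\Bigr)\int_{-1}^0\bigl(a_i(\nabla_iw)^2+\dot w_i^2+\dot w_{i+1}^2\bigr).$$
Together with (14), this gives
$$\operatorname{Var}\Phi\le C\,\mathbb E\sum_i\Bigl[\Bigl(1+\int_{-1}^0a_i^{-1}\Bigr)(\partial_{r_i}\Phi)^2+\|D_i\Phi\|_{L^2(dt)}^2\Bigr].$$
Apply this to signed powers of $\Phi$ minus its median, after truncation. Hölder's inequality then yields Lemma 6(c).

**5. Fourier modes.** By Cauchy–Schwarz, $\bar w=\mathbb Ew$ satisfies $\int(|\dot{\bar w}|^2+|\nabla\bar w|^2)\le C\,\mathbb E\int\mathcal Q(w)$. For a unit mode $f$, we have $|k|(f\cdot\bar w(0))^2\le C\int(|\dot{\bar w}|^2+|\nabla\bar w|^2)$. So (14) gives $\mathbb E(f\cdot u)^2\le C/|k|$.

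The bound $2|t|$ on time increments follows from reversibility and the spectral theorem. It also holds for the zero mode, which is a Brownian motion. Summing over the modes and using item 1 proves Lemma 6(b).

**6. Large gaps.** Let $h$ be large. Suppose a control makes the gap $r_0$ of $Y(0)$ exceed $2h$ with probability at least $1/2$. Then, with probability at least $1/4$, we have $\nabla_0w(0)\ge h$, while the gap $r_0$ of $X$ is at most $C$ during half of $[0,\sqrt h\,]$.

On this event, either $\nabla_0w$ drops by $h/2$ during that interval, or $D_{01}(\nabla_0w)\ge h/C$ during half of it. In both cases the integral in (16) is at least $h^{3/2}/C$. So $\mathcal H\ge h^{3/2}/C_2$ for some constant $C_2$.

Now apply (15) to $\Phi=(h^{3/2}/C_2)1_{\{r_0>2h\}}$. The supremum is at most $h^{3/2}/(2C_2)$. Hence $\nu(r_0>2h)\le e^{-h^{3/2}/(2C_2)}$, which completes the proof of Lemma 6. ∎
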